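\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\R{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Diffusion waves with a phase interface]{Global convergence to nonlinear diffusion waves with a phase interface for the Cahn--Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cahn--Hilliard equation in $\R$ with end states lying on opposite sides of the miscibility gap. The expected asymptotic profile is a self-similar solution of the two-phase Stefan problem whose jump is resolved by a kink. We prove that this wave is globally stable: for any wave strength and any $H^1$ perturbation, the solution has exactly one interface after a finite time and converges uniformly to a translate of the wave at an algebraic rate. For integrable perturbations the interface is located at $\sigma\sqrt t+x_*+o(1)$, and we compute $x_*$ explicitly. The proof is based on time-weighted estimates for the excess of the free energy over a regularization of its convex envelope.
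\end{abstract}

\maketitle

\section{Introduction}

To describe the separation of a binary alloy into two phases, Cahn and Hilliard \cite{Cahn,CH} introduced a model which in one space dimension reads
\begin{equation}\label{CH}
u_t=\mu_{xx},\qquad \mu=W'(u)-u_{xx},\qquad (x,t)\in\R\times\R^+.
\end{equation}
Here $u$ is the concentration, $\mu$ is the chemical potential and $W$ is a double-well free energy. We assume that
\begin{equation}\label{H}
W\in C^\infty(\R),\qquad W(\pm1)=0,\qquad W>0\ \text{elsewhere},\qquad \inf_{|u|\ge1}W''(u)>0 .
\end{equation}
The standard example is $W=\frac14(1-u^2)^2$. The interval $(-1,1)$ is the miscibility gap. Its endpoints are connected by a stationary kink $v$ of energy $e_*$, given by
\[
v'=\sqrt{2W(v)},\qquad \int_\R(v-\sgn)\,dx=0,\qquad e_*=\int_{-1}^1\sqrt{2W}\,du .
\]

The large-time behavior of \eqref{CH} has been studied extensively when $u(\pm\infty,t)=\pm1$. Stability of the kink under small localized perturbations was proved in \cite{BKT,CCO,Ho}, and under small $L^2$ perturbations in \cite{KS}. Optimal relaxation rates were obtained in \cite{OSW,OW} for data with energy below $3e_*$, a restriction which excludes additional interfaces. Configurations with several well separated interfaces are metastable and evolve exponentially slowly (cf. \cite{ABF,SW}).

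Much less is known when the chemical potentials at $\pm\infty$ differ, as they do when two alloys of generic compositions are joined in a diffusion couple. There is then no steady state, and an unbounded amount of energy is released as $t\to\infty$. By matched asymptotics, Pego \cite{Pego} found that the dynamics on the diffusive scale is governed by a Stefan problem. The corrections caused by the motion of an interface were computed formally in \cite{EGPK,EC}. Bellettini, Bertini, Mariani and Novaga \cite{BBMN} justified the Stefan limit on the one-dimensional torus for well-prepared data, using the scheme of \cite{SS}. They proved convergence in $H^{-1}$ and convergence of the rescaled energy. A result of this type does not detect $o(\sqrt t)$ additional interfaces at time $t$, and it locates the front only up to $o(\sqrt t)$. To our knowledge, the stability of the diffuse Stefan front as a solution of \eqref{CH} has remained open, even for weak waves and small perturbations. In this paper we prove it with no smallness assumption, for all end states
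\begin{equation}\label{end}
u_-<-1,\qquad u_+>1 .
\end{equation}

Let $\bar u_0(x)=u_\pm$ for $\pm x>0$. We consider initial data satisfying
\begin{equation}\label{data}
u|_{t=0}=u_0,\qquad u_0-\bar u_0\in L^2(\R),\qquad u_0'\in L^2(\R).
\end{equation}
On the scale $x\sim\sqrt t$ one expects that $W$ may be replaced by its convex envelope $F=W\mathbf 1_{\{|u|\ge1\}}$. This leads to the Stefan problem
\begin{equation}\label{Stefan}
\bar u_t=\bar\mu_{xx},\qquad \bar\mu=F'(\bar u),\qquad \bar u|_{t=0}=\bar u_0 .
\end{equation}
It has a self-similar solution $\bar u=\varphi(x/\sqrt t)$, $\bar\mu=\psi(x/\sqrt t)$, in which $\varphi$ jumps from $-1$ to $1$ at a point $\sigma$ and $\alpha_\pm:=\psi'(\sigma\pm)>0$ (Lemma \ref{wave}). Replacing the jump by the kink, we obtain the continuous profile
\[
\mathcal U(x,t)=\bar u(x,t)+(v-\sgn)(x-\sigma\sqrt t).
\]
Our main result is the following.

\begin{theorem}\label{main}
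Let \eqref{H}, \eqref{end} and \eqref{data} hold. Then \eqref{CH} has a unique global solution with $u-u_0\in C([0,\infty);H^1(\R))$. There exist $T_*>0$ and a function $\ell:[T_*,\infty)\to\R$ with the following properties.
\begin{enumerate}
\item[(i)] For $t\ge T_*$, the function $u(\cdot,t)$ has exactly one zero.
\item[(ii)] If $u_0-\bar u_0\in L^p(\R)$ with $1\le p\le2$, which is always the case for $p=2$, then
\begin{equation}\label{rate}
\|u(\cdot,t)-\mathcal U(\cdot-\ell(t),t)\|_{L^\infty(\R)}\le Ct^{-\frac1{6p}},\qquad t\ge T_* .
\end{equation}
If $p>1$, then $\ell(t)=o(t^{\frac12-\frac1{2p}})$ as $t\to\infty$.
\item[(iii)] If $u_0-\bar u_0\in L^1(\R)$, then $\ell(t)\to x_*$ as $t\to\infty$, where
\begin{equation}\label{shift}
\begin{split}
x_*&=\frac1{u_+-u_-}\left\{\beta\Big(\frac{u_+-1}{\alpha_+}-\frac{u_-+1}{\alpha_-}\Big)-\int_\R(u_0-\bar u_0)\,dx\right\},\\
\beta&=\frac\sigma4\int_\R(1-v^2)\,dx .
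\end{split}
\end{equation}
\end{enumerate}
\end{theorem}

The data may contain any number of interfaces, at arbitrary distances, as well as large spinodal regions. The integral of $u_0-\bar u_0$ in \eqref{shift} gives the usual mass shift of a diffusion wave (cf. \cite{HL}). The term containing $\beta$ has no counterpart in \eqref{Stefan}. It arises because the moving kink sustains a chemical potential $\beta/\sqrt t$. We do not expect the exponent in \eqref{rate} to be optimal, the constants $C$ and $T_*$ depend on the solution, and end states in $[-1,1]$ are not treated.

Section \ref{s2} contains the construction of the wave and introduces the excess energy. In Section \ref{s3} we prove global existence and show that only one interface survives. The convergence rate and the shift are obtained in Section \ref{s4}, where the proof of Theorem \ref{main} is completed.

\section{Reformulation of the problem}\label{s2}

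\noindent{\it Notations.} We write $\|\cdot\|$ and $\|\cdot\|_\infty$ for the norms of $L^2(\R)$ and $L^\infty(\R)$, and $(a)_+=\max\{a,0\}$. Integrals without limits are taken in $x$ over $\R$. The letters $c,C$ denote positive constants independent of time. We fix $k>0$ and $\delta\in(0,\frac12)$ such that $W''(u)\ge k^2$ for $|u|\ge1-\delta$, and set
\[
G=W-F,\qquad \Theta=v-\sgn,\qquad \Psi(x)=\int_{-\infty}^x\Theta .
\]
The functions $\Theta,\Psi,v',v''$ are $O(e^{-k|x|})$. Moreover $G'(u)^2+(1-|u|)_+^2\le CG(u)$, and $W''$ is bounded from below. We denote by $U_+$ and $U_-$ the inverses of $W'$ on $[1,\infty)$ and $(-\infty,-1]$, and put $\mu_\pm=W'(u_\pm)$.

\subsection{Nonlinear diffusion waves}

\begin{lemma}\label{wave}
There exist $\sigma\in\R$ and a continuous function $\psi$, smooth on $(-\infty,\sigma]$ and on $[\sigma,\infty)$, such that $\psi(\sigma)=0$, $\psi(\pm\infty)=\mu_\pm$ and, on both half-lines,
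\[
\psi'>0,\qquad \psi'+|\psi''|\le Ce^{-c\xi^2}.
\]
With $\varphi=U_\pm(\psi)$ for $\pm(\xi-\sigma)>0$, we have $\psi''=-\frac\xi2\varphi'$ in distributions. In particular $\sigma=\alpha_--\alpha_+$.
\end{lemma}

\begin{proof}
Extend $U_+'|_{[0,\mu_+]}$ and $U_-'|_{[\mu_-,0]}$ to smooth functions $a_\pm$ on $\R$ lying between two positive constants. Given $(\alpha_-,\alpha_+)\in[0,M]^2$, put $\sigma=\alpha_--\alpha_+$ and solve $\psi''=-\frac\xi2a_\pm(\psi)\psi'$ for $\pm(\xi-\sigma)\ge0$, with $\psi(\sigma)=0$ and $\psi'(\sigma\pm)=\alpha_\pm$. Then
\[
\psi'(\xi)=\alpha_\pm\exp\Big(-\int_\sigma^\xi\frac\eta2a_\pm(\psi(\eta))\,d\eta\Big).
\]
This gives the Gaussian bounds and the continuity of $\psi(\pm\infty)$ in $(\alpha_-,\alpha_+)$. If $\alpha_+=0$, then $\psi(+\infty)=0<\mu_+$. If $\alpha_+=M$, then $\sigma\le0$ and $\psi'\ge Me^{-C\xi^2}$ for $\xi\ge0$, so $\psi(+\infty)>\mu_+$ for large $M$. The same holds for $|\psi(-\infty)|$ and $|\mu_-|$ on the other two sides of the square. By the Poincar\'e--Miranda theorem there is a point with $\psi(\pm\infty)=\mu_\pm$, and there $\alpha_\pm>0$. The relation $\alpha_+-\alpha_-=-\sigma$ is the required jump condition.
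\end{proof}

We fix such a profile; its uniqueness follows from Theorem \ref{main}. Since $(\xi\varphi+2\psi')'=\varphi$, the function $\bar P=x\bar u+2t\bar\mu_x$ is continuous and satisfies
\begin{equation}\label{Pbar}
\bar P_x=\bar u,\qquad \bar P_t=\bar\mu_x,\qquad \bar P\ge(\alpha_++\alpha_-)\sqrt t+|x-\sigma\sqrt t| .
\end{equation}

\subsection{The excess energy}

Let $F^*$ be the Legendre transform of $F$, and let
\[
\gamma(u,\nu)=F(u)+F^*(\nu)-u\nu\ge0 .
\]
For $\nu\ge0$ and $a=\max\{u,1\}$, the uniform convexity of $W$ on $[1,\infty)$ gives
\begin{equation}\label{gam}
\begin{gathered}
\gamma(u,\nu)=\gamma(a,\nu)+F(\min\{u,-1\})+\nu(1-u)_+,\\
\frac{k^2}2(a-U_+(\nu))^2\le\gamma(a,\nu)\le\frac1{2k^2}(F'(a)-\nu)^2 .
\end{gathered}
\end{equation}
Symmetric formulas hold for $\nu\le0$. Consequently
\begin{equation}\label{gam2}
\begin{gathered}
|u-\bar u|\le2\cdot\mathbf 1_{\{|x-\sigma\sqrt t|\le\sqrt t\}}+C\gamma(u,\bar\mu)^{1/2},\\
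|F'(u)-\nu|^2\le C_M\gamma(u,\nu)\quad\text{if }|u|,|\nu|\le M .
\end{gathered}
\end{equation}
Let $\mathcal A$ be the affine space of all $\nu$ with $\nu_x\in L^2(\R)$ and $\nu-\mu_\pm\in L^2(\R^\pm)$. We define
\begin{gather*}
X=\int\Big(\frac12u_x^2+G(u)\Big),\qquad \Gamma(u,\nu)=\int\gamma(u,\nu),\\
\E=X+\Gamma(u,\bar\mu),\qquad D=\|\mu_x\|^2 .
\end{gather*}
Thus $X$ is the interfacial energy and $\E$ is the energy relative to the wave. Note that $D>0$ because $\mu_-\ne\mu_+$. From $\int\mu_xu_x=\int(u_{xx}^2+W''(u)u_x^2)$ we get
\begin{equation}\label{uxx}
\|u_x\|_{H^1}^2\le C(X+D).
\end{equation}
Our main tool is the \emph{excess energy} at the time scale $\tau>0$,
\begin{equation}\label{Y}
Y_\tau=X+\min_{\nu\in\mathcal A}\Big\{\Gamma(u,\nu)+\frac\tau2\|\nu_x\|^2\Big\}.
\end{equation}
Formally, it is the free energy minus the Moreau--Yosida regularization (cf. \cite{Br}) of $\int F(u)$ in $\dot H^{-1}$. Truncating $\nu$ at $\pm\|F'(u)\|_\infty$ does not increase the expression in braces. Hence, by \eqref{gam2}, the direct method and strict convexity, there is a unique minimizer $\nu$, and $\|\nu\|_\infty\le\|F'(u)\|_\infty$. Clearly $Y_\tau$ is nondecreasing in $\tau$. For the minimizer we write
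\[
\DD=\|(\mu-\nu)_x\|^2 .
\]

We shall deduce Theorem \ref{main} from the next two propositions.

\begin{proposition}\label{single}
The solution is global, $X$ is bounded for $t\ge1$, and $D\to0$ as $t\to\infty$. For large $t$ the function $u(\cdot,t)$ has a single zero $z(t)$, and the set
\[
\M=\{x:|u(x,t)|\le1-\delta\}
\]
stays within a bounded distance of $z(t)$. Moreover $u(z(t)+\cdot,t)$ converges in $C^1_{loc}$ to a translate of $v$.
\end{proposition}

\begin{proposition}\label{decay}
There is a function $s(t)$, defined for large $t$, such that $\ell=s-\sigma\sqrt t$ satisfies the assertions {\rm(ii)} and {\rm(iii)} of Theorem \ref{main}.
\end{proposition}

Let us explain the ideas of the proofs. The energy released up to time $t$ is of order $\sqrt t$, which would suffice to create many interfaces, so the usual energy inequality does not control their number. We show instead that $Y_\tau'\le CY_\tau/\tau^2$. This follows from a quantitative form of the comparison of slopes in \cite{BBMN}. At sufficiently many times $Y_\tau$ is close to $e_*$ times the number of zeros, and so this number is eventually constant. By \eqref{Pbar}, a mass of order $\sqrt t$ has to cross every interface. We show that interior interfaces cannot transmit that much, so only one interface remains. Its position is then found from energy estimates for the anti-derivative of the perturbation, a technique which was used for diffusion waves in \cite{HL}.

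\section{Global existence and coarsening. Proof of Proposition \ref{single}}\label{s3}

After subtraction of a smooth step function, \eqref{CH} is a semilinear parabolic equation whose nonlinearity is Lipschitz from bounded sets of $H^1$ to $H^{-1}$. By the standard theory (cf. \cite{He}) it has a unique maximal solution, with $u-u_0\in C([0,T);H^1)$ and $\mu_x\in L^2_{loc}([0,T);L^2)$. For $t>0$, $u_x$ is smooth with values in every $H^m$. The solution continues as long as $\|u-u_0\|_{H^1}$ stays bounded.

\begin{lemma}\label{basic}
The solution is global, and for $t\ge1$,
\begin{equation}\label{E}
\E'+\frac12D\le Ct^{-1/2},\qquad \E+\|u-\bar u\|^2+\int_1^tD\,dt'\le C\sqrt t .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{gam2} and Lemma \ref{wave},
\[
\E'=-\int(\mu-\bar\mu)_x\mu_x-\int\bar\mu_t(u-\bar u)\le-\frac12D+Ct^{-1/2}+Ct^{-3/4}\E^{1/2}.
\]
The last term is at most $\E/(4t)+Ct^{-1/2}$. Hence $\E\le C\sqrt t$ from any positive time on. Since $\|u-\bar u\|^2\le C(\sqrt t+\E)$ by \eqref{gam2}, all the assertions follow.
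\end{proof}

The next two lemmas concern a fixed time, and their constants depend only on $W$. We call a component $I$ of $\R\setminus\M$ \emph{active} if $\sup_I|u|>1$. Set
\[
d(b)^2=\int e^{-k|x-b|}\mu_x^2 .
\]
We first prove a one-sided Gibbs--Thomson inequality. It uses the discrepancy $\frac12u_x^2-W(u)$ familiar from Modica's estimate \cite{Mo}.

\begin{lemma}\label{GT}
There are $A>0$ and $D_0\in(0,1]$ such that the following holds if $D\le D_0$. Every active component $I$ has length at least $c$, and at each of its finite endpoints $b$,
\[
(\sgn u|_I)\,\mu(b)\le A\,d(b).
\]
\end{lemma}

\begin{proof}
The proof uses only that $u$ is bounded and $0<D\le D_0$. By symmetry we may therefore assume that $u>0$ on $I$ and that $b=0$ is the left endpoint. Put $d=d(0)$ and $m=\mu(0)$, and suppose that $m>Ad$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{g1}
|\mu(x)-m|\le Cd\,e^{k|x|/2}.
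\end{equation}
The constants $C$ in the first three steps do not depend on $A$ or $D_0$.

\noindent{\bf Step 1.} Let $x_1>0$ be the first point where $u=1$. On $(0,x_1)$ the function $w=1-u$ satisfies $-w_{xx}+k^2w\le-\mu\le Cde^{kx/2}$. By comparison, $w\le e^{-kx}+Cde^{kx/2}$. Let $y=\min\{x_1,\frac2{3k}\log\frac1d\}$. Then $w\le Ce^{-kx}$ on $(0,y)$, $w(y)\le Cd^{2/3}$ and $\mu(y)\le m+Cd^{2/3}$. We integrate
\[
\Big(\frac12u_x^2-W(u)-\mu w\Big)_x=-\mu_xw
\]
over $(0,y)$. For $H_0=\frac12u_x^2-W(u)$ this gives
\[
H_0(0)\ge\delta m-Cd-Cmd^{2/3}\ge\tfrac34\delta m,
\]
if $A$ is large and $D_0$ is small.

\noindent{\bf Step 2.} Let $(x_2,0]$ be the maximal interval on which $u>-1$ and $H_0>\frac12\delta m$. Since $u_x(0)\ge0$, we have $u_x>(2W(u)+\delta m)^{1/2}$ there. Thus $x_2$ is finite. As $2W(u)\ge k^2(1+u)^2$ for $u\le-1+\delta$, integration of $dx=du/u_x$ yields
\begin{equation}\label{g2}
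e^{k|x|}\le C+\frac C{1+u(x)+\sqrt m}\qquad\text{on }[x_2,0].
\end{equation}
From $H_{0x}=-\mu u_x$, \eqref{g1} and \eqref{g2} we obtain
\[
H_0(x_2)\ge\tfrac34\delta m-Cd\int_{-1}^1(1+u)^{-1/2}du>\tfrac12\delta m
\]
for large $A$. Therefore $u(x_2)=-1$ and $u_x(x_2)\ge\sqrt{\delta m}$.

\noindent{\bf Step 3.} The bounded function $w=-1-u$ is positive on a maximal interval $(x_3,x_2)$, where $x_3\ge-\infty$. There $-w_{xx}+k^2w\le-\mu\le Cde^{k|x|/2}$, so
\[
w\le Cd\big(e^{k|x|/2}-e^{k|x_2|/2}e^{-k|x-x_2|}\big).
\]
Comparing the slopes at $x_2$ and using \eqref{g2}, we get $\sqrt{\delta m}\le Cd(1+m^{-1/2})$. Since $d\le1$, this implies $m\le Cd$, a contradiction for large $A$.

Finally, if $|I|\le1$, then $\mu\le C$ on $I$ by what was just proved. Hence $u_{xx}=W'(u)-\mu\ge-C$ on $I$, and $\delta\le C|I|^2$.
\end{proof}

Let $R\ge1$ and $\Lambda=c_1\tau$, where $c_1$ is fixed in the next lemma. We call a component of $\R\setminus\M$ \emph{short} if its length is at most $\Lambda/R$, and \emph{long} otherwise. With $\rho(x)=\operatorname{dist}(x,\M)$, set
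\[
\omega=\begin{cases}e^{-k\rho}&\text{on long components},\\ e^{-k\rho/R}&\text{elsewhere},\end{cases}
\qquad D_\omega=\int\omega\mu_x^2\le D .
\]

\begin{lemma}\label{key}
There are $c_1,\tau_0,C>0$, independent of $R$, such that for $D\le D_0$ and $\tau\ge\tau_0$,
\begin{equation}\label{keyineq}
Y_\tau-X\le\frac\tau2\Big(D-\frac12D_\omega\Big)+C\Big(D+\frac X\tau\Big).
\end{equation}
\end{lemma}

\begin{proof}
We construct a competitor $q$ for \eqref{Y}, assuming $\Lambda\ge1$.

\noindent{\bf Step 1.} By Lemma \ref{GT}, each unit interval contains a bounded number of endpoints of active components. In particular there are finitely many such components. For an active $I$, let $d_I$ and $n_I$ be the sums of $d(b)$ and of $|u_x(b)|$ over its finite endpoints. By the Sobolev inequality and \eqref{uxx},
\begin{equation}\label{k1}
\sum_Id_I^2\le C\int e^{-k\rho}\mu_x^2\le CD_\omega,\qquad \sum_In_I^2\le C(X+D).
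\end{equation}
Let $\chi=(1-\rho/\Lambda)_+$ on long components and $\chi=1$ elsewhere. On an active $I$ with $u>0$, choose $x_I\in I$ and define
\[
h_I=Ad_I+\int_I\omega|\mu_x|,\qquad \vartheta=h_I+\int_{x_I}^x\omega\mu_x,\qquad q=(\mu-\chi\vartheta)_+ .
\]
On active components with $u<0$ we use the same construction for $(-\mu,-q)$. Elsewhere we put $q=\vartheta=0$. Since $Ad_I\le\vartheta\le2h_I$ on $I$, Lemma \ref{GT} shows that $q$ vanishes at the finite endpoints. Also $q=\mu$ for large $|x|$. Thus $q\in\mathcal A$.

We have $h_I^2\le Cd_I^2+C\int_I\omega\mu_x^2$ if $I$ is long, and $h_I^2\le Cd_I^2+CR\int_I\omega\mu_x^2$ if $I$ is short. Hence
\begin{equation}\label{k2}
\|\chi\vartheta\|^2\le C\Lambda D_\omega,\qquad \|\chi_x\vartheta\|^2\le CD_\omega/\Lambda .
\end{equation}
Moreover $|q_x|\le(1-\chi\omega)|\mu_x|+|\chi_x\vartheta|$ a.e., and $(1-\chi\omega)^2\le1-\omega+C/\Lambda$. It follows that
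\begin{equation}\label{k3}
\|q_x\|^2\le D-\frac78D_\omega+\frac{CD}\Lambda,\qquad \int e^{-k\rho}q_x^2\le CD_\omega .
\end{equation}

\noindent{\bf Step 2.} Outside the active components $|u|\le1$ and $q=0$, so $\gamma(u,q)=0$. Let $I$ be active, say with $u>0$. Write $u_x=y_1+y_2$, where $y_1\in H^1_0(I)$ solves $-y_1''+W''(u)y_1=\mu_x$. Then $\int_Iy_1'^2\le C\int_I\mu_x^2$.

The function $y_2$ solves the homogeneous equation. The solution which equals $1$ at one end of $I$ and $0$ at the other is nonnegative and convex, hence monotone, and it is at most $e^{-k\rho}$. Since $u_x\ge0$ at the left end and $u_x\le0$ at the right end, we obtain
\[
\pi:=-y_2'\ge0,\qquad |y_2|\le n_Ie^{-k\rho}.
\]
On $I$ we have $W'(u)=\mu+y_1'-\pi$ and $F'(u)=(W'(u))_+$. Thus
\[
|F'(u)-q|\le|y_1'|+\chi\vartheta+\min\{q,\pi\}.
\]
At points where $q>0$ and $u<1$ we also have $k^2(1-u)\le\pi+|y_1'|-q$. By \eqref{gam},
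\[
\gamma(u,q)\le C\big(y_1'^2+\chi^2\vartheta^2+q\pi\big)\qquad\text{on }I .
\]
Finally,
\[
\int_Iq\pi=\int_Iq_xy_2\le Cn_I\Big(\int_Ie^{-k\rho}q_x^2\Big)^{1/2}.
\]
Summing over $I$ and using \eqref{k1}--\eqref{k3}, we find
\[
\Gamma(u,q)\le CD+C\Lambda D_\omega+C(X+D)^{1/2}D_\omega^{1/2}\le C_0\Lambda D_\omega+CD+\frac{CX}\Lambda .
\]
Together with \eqref{k3}, this gives \eqref{keyineq} for $c_1=3/(16C_0)$.
\end{proof}

\begin{lemma}\label{excess}
Let $\tau(t)\ge\tau_0$ be a $C^1$ function with $0\le\tau'\le\frac18$, and let $Y=Y_{\tau(t)}$. If $\tau_0$ is large enough, then at almost every time at which $Y\le D_0\tau/4$,
\begin{equation}\label{Yineq}
Y'+\frac14(\DD+D_\omega)\le\frac{C_1Y}{\tau^2}+\tau'D .
\end{equation}
The constant $C_1$ depends only on $W$.
\end{lemma}

\begin{proof}
For fixed $\nu\in\mathcal A$, the time derivative of $X+\Gamma(u,\nu)$ is $-\int(\mu-\nu)_x\mu_x$. The minimizers satisfy $\|\nu_x\|^2\le2(Y-X)/\tau$. Hence $Y$ is locally a minimum of uniformly Lipschitz functions, and a.e.
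\[
Y'=\frac12\big(\|\nu_x\|^2-D-\DD\big)+\frac{\tau'}2\|\nu_x\|^2 .
\]
We claim that
\[
\|\nu_x\|^2\le D-\frac12D_\omega+C\Big(\frac D\tau+\frac X{\tau^2}\Big).
\]
For $D\le D_0$ this follows from \eqref{keyineq}. For $D>D_0$ it follows from $\|\nu_x\|^2\le D_0/2\le D/2$. It remains to use $D\le2\DD+4Y/\tau$ in the term $D/\tau$, and $\|\nu_x\|^2\le2D+2\DD$ in the term containing $\tau'$.
\end{proof}

From now on $\eps=10^{-3}$. We introduce the anti-derivative
\[
P(x,t)=\int_0^xu_0+\int_0^t\mu_x\,dt',\qquad P_x=u,\qquad P_t=\mu_x .
\]

\begin{lemma}\label{rough}
For large $t$ and $0<\tau\le2\sqrt t$,
\begin{gather}
Y_\tau\le Ct^\eps,\qquad \int_1^t\E\,dt'\le Ct^{1+\eps},\qquad \inf_xP(x,t)\ge c\sqrt t,\label{r1}\\
\E(t)+\int_t^{t+t^{0.9}}D\,dt'\le Ct^{0.4}.\label{r2}
\end{gather}
Moreover,
\begin{equation}\label{r3}
\|u\|_\infty\le C\quad\text{and}\quad\|\mu-\bar\mu\|_\infty\le Ct^{-1/80}\qquad\text{whenever }D\le t^{-0.45}.
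\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Take $\tau=K\sqrt t$ with $K\ge2$. The competitor $\bar\mu$ gives $Y\le C\sqrt t+CK$. Fix $K$ so large that $C_1/K^2\le\eps$ and Lemma \ref{excess} applies for $t\ge t_0$, with some $t_0$. Multiplying \eqref{Yineq} by $t^{-\eps}$, we get
\[
(t^{-\eps}Y)'+\tfrac14t^{-\eps}\DD\le Kt^{-1/2-\eps}D .
\]
The right-hand side is integrable by \eqref{E}. Hence $Y+\int_{t_0}^t\DD\,dt'\le Ct^\eps$.

\noindent{\bf Step 2.} Let $r=u_0-\bar u_0$ and $V=\int_0^t(\mu-\bar\mu)_x\,dt'$. Then $V\in H^1$ and $V_x=u-\bar u-r$. We have
\[
(\nu-\bar\mu)V_x=\gamma(u,\bar\mu)-\gamma(u,\nu)+\gamma(\bar u+r,\nu)-\gamma(\bar u+r,\bar\mu),
\]
and $\gamma(\bar u+r,\bar\mu)\le Cr^2$. Writing $V_t=(\mu-\nu)_x+(\nu-\bar\mu)_x$, we obtain
\[
\frac12\frac d{dt}\|V\|^2+\E\le\|V\|\DD^{1/2}+Y+C .
\]
By Step 1, $\|V\|^2+\int_1^t\E\,dt'\le Ct^{1+\eps}$. With \eqref{E} this gives $\|V\|_\infty^2\le\|V\|\|V_x\|=o(t)$. Since $P=\bar P+V+\int_0^xr$ and $|\int_0^xr|\le C|x|^{1/2}$, the lower bound for $P$ follows from \eqref{Pbar}. This proves \eqref{r1}.

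There is a time in $[t-t^{0.9},t]$ at which $\E\le Ct^{0.1+\eps}$. Integrating \eqref{E} from that time gives \eqref{r2}.

\noindent{\bf Step 3.} Let $D\le t^{-0.45}$. Every interval of length $\E+2$ contains a unit interval on which the integral of $\frac12u_x^2+\gamma(u,\bar\mu)$ is at most $1$. There $u$ is bounded in $H^1$. Testing $\mu=W'(u)-u_{xx}$ with a bump function, we find a point of this interval with $|\mu|\le C$. Thus $\|\mu\|_\infty\le C+((\E+2)D)^{1/2}\le C$. At a maximum of $u$ we have $W'(u)\le\mu$, and at a minimum $W'(u)\ge\mu$. Hence $\|u\|_\infty\le C$.

For $\nu\in\mathcal A$ with $\|\nu\|_\infty\le C$, the identity $\mu-\nu=G'(u)-u_{xx}+F'(u)-\nu$ together with \eqref{gam2} and \eqref{uxx} now yields
\begin{equation}\label{r4}
\|\mu-\nu\|_\infty^4\le C\big(X+D+\Gamma(u,\nu)\big)\|(\mu-\nu)_x\|^2 .
\end{equation}
For $\nu=\bar\mu$ the right-hand side is at most $Ct^{-0.05}$.
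\end{proof}

Let $N(t)$ be the number of zeros of $u(\cdot,t)$.

\begin{lemma}\label{quant}
For large $T$, the interval $[T,T+T^{0.9}]$ contains a time $t$ with
\begin{equation}\label{good}
D(t)\le Ct^{-1/2},\qquad |X(t)-N(t)e_*|\le Ct^{-0.002}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Take $\tau=T^{0.47}$. By \eqref{r1} and \eqref{Yineq}, the integral of $\DD$ over the interval is at most $CT^\eps$. By \eqref{r1} and \eqref{r2} we can therefore choose $t$ such that
\[
D\le CT^{-1/2},\qquad \E\le CT^{0.1+\eps},\qquad \DD\le CT^{-0.9+\eps}.
\]
At this time $X\le CT^\eps$, and $u,\nu$ are bounded by \eqref{r3}. Lemma \ref{key} gives
\[
\|F'(u)-\nu\|^2\le C\Gamma(u,\nu)\le CT^{-0.03},\qquad \|\nu_x\|^2\le CT^{-1/2},
\]
and \eqref{r4} gives $\|\mu-\nu\|_\infty^2\le CT^{-0.449}$.

Let $\Omega=\{|u|<1\}$. By \eqref{gam2}, $\int_\Omega\bar\mu^2\le C\E$. Since $\bar\mu^2\ge c\min\{(x-\sigma\sqrt t)^2/t,1\}$, we have $|\Omega|\le2L+CT\E/L^2$ for $L\le\sqrt T$. Hence $|\Omega|\le CT^{0.367}$. The function $g=G'(u)-u_{xx}=(\mu-\nu)+(\nu-F'(u))$ thus satisfies
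\[
\int_\Omega g^2\le CT^{-0.03}.
\]
Outside $\Omega$ we use \eqref{uxx} to get
\[
k^2\int_{\R\setminus\Omega}u_x^2\le\int F'(u)_xu_x=\int\nu_xu_x-\int(F'(u)-\nu)u_{xx}\le CT^{-0.014}.
\]
Let $H=\frac12u_x^2-G(u)$. Then $H(\pm\infty)=0$ and $H_x=-gu_x$, and $g=-u_{xx}$ outside $\Omega$. The last two estimates imply
\[
\|H\|_\infty\le\eta:=T^{-0.006}.
\]

\noindent{\bf Step 2.} Choose $\lambda=C\sqrt\eta$ such that $W\ge2\eta$ on $[-1+\lambda,1-\lambda]$. On $\{|u|\le1-\lambda\}$ we have $u_x^2\ge2\eta$. Thus on each component $J$ of $\{|u|<1-\lambda\}$, the function $u$ passes monotonically between the values $\pm(1-\lambda)$, and there are exactly $N$ components. Since $\big||u_x|-\sqrt{2W(u)}\big|\le\sqrt{2\eta}$ on $J$,
\[
\int_J\Big(\frac12u_x^2+G(u)\Big)=\int_{-1+\lambda}^{1-\lambda}\Big(|u_x|-\frac H{|u_x|}\Big)du=e_*+O(\sqrt\eta).
\]
In particular $N\le CX$.

Let $\zeta$ be the odd continuous function which is linear on $[0,1-\lambda]$, equals $u-1$ on $[1-\lambda,1]$ and vanishes on $[1,\infty)$. Then
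\[
\int\big(\zeta'(u)u_x^2+G'(u)\zeta(u)\big)=\int_\Omega g\zeta(u)\le CT^{-0.015}X^{1/2}.
\]
For $1-\lambda<|u|<1$ we have $\zeta'=1$, and $G'\zeta\ge G$ by convexity. For $|u|<1-\lambda$ we have $\zeta'\ge-2\lambda$ and $G'\zeta\ge-C\lambda G$, because $G'\zeta\ge0$ when $|u|\ge1-\delta$. Hence the set $\{1-\lambda\le|u|<1\}$ contributes at most $C\lambda X+CT^{-0.014}$ to $X$. Adding the three regions, we get $|X-Ne_*|\le CT^\eps\sqrt\eta=CT^{-0.002}$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{single}.} The argument has three steps.

\noindent{\bf Step 1.} Choose times $t_n$ satisfying \eqref{good} with $t_n+1\le t_{n+1}\le t_n+2t_n^{0.9}$. On $[t_n,t_{n+2}]$ take $\tau=t_n^{0.47}$. By Lemma \ref{key}, $Y_\tau=Ne_*+o(1)$ at $t_n,t_{n+1},t_{n+2}$. By \eqref{Yineq} and \eqref{r1},
\[
Y_\tau(t)+\frac14\int_{t_n}^t\DD\,dt'\le Y_\tau(t_n)+Ct_n^{\eps-0.04}=N(t_n)e_*+o(1),\qquad t_n\le t\le t_{n+2}.
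\]
Thus $N(t_{n+1})\le N(t_n)$ for large $n$, and $N(t_n)$ is eventually equal to a constant $N$. The same inequality then shows that $X$ is bounded and that $\int_{t_n}^{t_{n+2}}\DD\,dt\to0$. Since $D\le2\DD+4Y_\tau/\tau$, we obtain $\int_{t-1}^tD\,dt'\to0$. Furthermore
\begin{equation}\label{Dprime}
\frac12D'=-\int\big(u_{xt}^2+W''(u)u_t^2\big)\le-\|\mu_{xxx}\|^2+C\|\mu_x\|\|\mu_{xxx}\|\le CD .
\end{equation}
Hence $D(t)\to0$.

\noindent{\bf Step 2.} Let $t\to\infty$ along a sequence, and let $x_t\in\M$. By \eqref{uxx}, a subsequence of $u(x_t+\cdot,t)$ converges in $C^1_{loc}$ to a function $w$ with $w'\in H^1$, $G(w)\in L^1$ and $|w(0)|\le1-\delta$. Since $D\to0$, we have $W'(w)-w''=m$, where $m=\lim\mu(x_t,t)$. In particular $F'(w)-m\in L^2$.

If $m>0$, uniform continuity gives $w(\pm\infty)=U_+(m)$, and so $\frac12w'^2=G(w)+\gamma(w,m)$. The right-hand side is positive at a minimum point of $w$, which is absurd. Similarly $m<0$ is impossible. Thus $m=0$, $W(w)\in L^1$ and $\frac12w'^2=W(w)$. Therefore $w$ is a translate of $v$ or of $v(-\,\cdot)$.

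It follows that $\sup_\M|\mu|\to0$, and that for large $t$ every point of $\M$ lies within a bounded distance of a zero. It also follows that all zeros are simple and that their mutual distances tend to infinity. Locally in time the zeros lie in a compact set. Hence they form smooth curves $z_1(t)<\dots<z_N(t)$, and $N$ is odd.

\noindent{\bf Step 3.} Suppose that $N\ge3$. Fix $R\ge1$ and take $\tau=\sqrt T$, with $T$ large. By Lemmas \ref{key} and \ref{quant}, $Y_\tau\le C$ at some time in $[T/2,T]$. Then \eqref{Yineq} and Gronwall's inequality give
\begin{equation}\label{budget}
\int_T^{2T}D_\omega\,dt\le C_2,
\end{equation}
where $C_2$ does not depend on $R$. Consider
\[
h(t)=\max_{|x-z_2(t)|\le2R}\frac1{2R}\int_{x-R}^{x+R}P(y,t)\,dy .
\]
For large $t$ we have $u>0$ on $[z_2-4R,z_2)$ and $u<0$ on $(z_2,z_2+4R]$. Thus the maximum is attained within distance $R$ of $z_2$, and locally in time it can be taken over a fixed interval. So $h$ is locally Lipschitz, and a.e.
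\[
h'\le(2R)^{-1/2}\|\mu_x\|_{L^2(z_2-2R,z_2+2R)} .
\]

At times with $D\le t^{-0.45}$, Step 2 and \eqref{r3} give $\sup_\M|\bar\mu|=o(1)$, so $\M$ has diameter $o(\sqrt t)$. Then all bounded components are short, and $\omega\ge e^{-2k}$ on $[z_2-2R,z_2+2R]$. By \eqref{E}, the remaining times in $[T,2T]$ have measure at most $CT^{0.95}$. At those times $\omega\ge e^{-2kR}$ on the same interval. Hence \eqref{budget} implies
\[
h(2T)-h(T)\le CR^{-1/2}\sqrt T+C_RT^{0.475},
\]
with $C$ independent of $R$. Summing over dyadic intervals, we get $\liminf_{t\to\infty}h(t)/\sqrt t\le CR^{-1/2}$. For large $R$ this contradicts the bound $h\ge\inf_xP\ge c\sqrt t$ of \eqref{r1}. Hence $N=1$, and the remaining assertions follow from Step 2. \qed

\section{The convergence rate and the shift}\label{s4}

Throughout this section $t$ is large. By Proposition \ref{single}, the bound on $\|u_x\|$ and the implicit function theorem, there is a smooth function $s(t)$ with
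\[
\int u(x,t)v'(x-s(t))\,dx=0,\qquad u(s(t)+\cdot,t)\to v\quad\text{in }C^1_{loc}.
\]
From now on $v,\Theta,\Psi$ are evaluated at $y=x-s(t)$. Set
\[
f=u-v,\qquad w=u_t+s'u_x,\qquad j=\|\mu_x\|_\infty,\qquad j_0=\min\{j,D^{1/2}\}.
\]
Then $\int fv'=\int wv'=0$. Since $s'\int u_xv'=\int\mu_xv''$, we have $|s'|\le Cj_0$. Lemma \ref{GT}, applied to the two unbounded components, bounds $\mu(s)$ from above and below, so that
\begin{equation}\label{mu}
|\mu|\le Cj_0(1+|y|).
\end{equation}

We remove the inner layer by setting
\[
u^\flat=u-\Theta=\sgn y+f,\qquad \mu^\flat=\mu+s'\Psi .
\]
Then $u^\flat\sgn y\ge1-\delta$. Indeed, $f\to0$ for bounded $y$, and $u^\flat\sgn y\ge u\sgn y$ everywhere. Moreover
\begin{equation}\label{flat}
\mu^\flat_{xx}=w-s'f_x\quad\text{for }y\ne0,\qquad \mu^\flat_x(s+)-\mu^\flat_x(s-)=-2s' .
\end{equation}

We shall use the coercivity estimate
\begin{equation}\label{coer}
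\int(\phi_x^2+a\phi^2)\ge c\|\phi\|_{H^1}^2-C\Big(\int\phi v'\Big)^2
\end{equation}
for $a=W''(u)$ and for $a=\int_0^1W''(v+\lambda f)\,d\lambda$. For $a=W''(v)$ it holds because $v'>0$ is the ground state of $-\partial_x^2+W''(v)$ and the essential spectrum is positive. Our two coefficients converge to $W''(v)$ locally uniformly in $y$, and they are at least $k^2$ for $|y|\ge C$. Thus \eqref{coer} follows by using a partition $\chi_1^2+\chi_2^2=1$ on a large fixed scale.

The first lemma gives a differential inequality for the dissipation, in the spirit of \cite{OW}.

\begin{lemma}\label{diss}
For large $t$ and $T$ we have $\|u\|_\infty\le C$ and
\begin{equation}\label{d1}
\|f_x\|_{H^1}^2\le CD\le Ct^{-1/2},\qquad \int_T^{2T}\big(\|w\|^2+\sqrt T\,j^4\big)dt\le CT^{-1/2}.
\end{equation}
Moreover, for some $\eta\in(0,k/4)$,
\begin{equation}\label{d2}
\|e^{-\eta|y|}f\|_{H^1}\le Cj_0,\qquad \|f_{xx}\|\le C(\|w\|+j+D).
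\end{equation}
\end{lemma}

\begin{proof}
We first consider times with $D\le t^{-0.45}$, at which $u$ is bounded by \eqref{r3}.

\noindent{\bf Step 1.} We have $-f_{xx}+af=\mu$ with the second coefficient in \eqref{coer}. For $\phi=e^{-\eta|y|}f$ this gives
\[
\int(\phi_x^2+a\phi^2)=\eta^2\|\phi\|^2+\int e^{-\eta|y|}\mu\phi .
\]
Also $|\int\phi v'|=|\int\phi(1-e^{\eta|y|})v'|\le C\eta\|\phi\|$. For small $\eta$, the first estimate in \eqref{d2} follows from \eqref{coer} and \eqref{mu}.

Let $\mathcal L=-\partial_x^2+W''(u)$ and $b=(W''(u)-W''(v))v'$. Then $\|b\|_{H^1}\le Cj_0$, and
\[
\mathcal Lf_x=\mu_x-b,\qquad \mathcal Lf_{xx}=w-s'u_x-W'''(u)(v'+f_x)f_x-b_x .
\]
Both $\int f_xv'$ and $\int f_{xx}v'$ are $O(j_0)$. Hence \eqref{coer} gives first $\|f_x\|_{H^1}\le CD^{1/2}$, and then the second estimate in \eqref{d2}.

\noindent{\bf Step 2.} By \eqref{flat}, $|s'|\le\|\mu^\flat_x\|_\infty$, so $j\le C\|\mu^\flat_x\|_\infty$. The Sobolev inequality on each half-line gives $j^2\le CD^{1/2}(\|w\|+jD^{1/2})$. Therefore
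\begin{equation}\label{j}
j^2\le CD^{1/2}\|w\|+CD^2 .
\end{equation}
We insert $u_t=w-s'u_x$ into \eqref{Dprime}. Since $\mathcal Lu_x=\mu_x$ and $u_x=v'+f_x$,
\begin{align*}
-\frac12D'&=\int w\mathcal Lw-2s'\int w\mu_x+s'^2\int u_x\mu_x\\
&\ge c\|w\|^2-CjD^{1/2}\|w\|-Cj^2(j+D).
\end{align*}
By \eqref{j} and Young's inequality,
\begin{equation}\label{D3}
D'+c\|w\|^2\le CD^3 .
\end{equation}
Thus $(D^{-2})'\ge-C$ as long as $D\le t^{-0.45}$. By Lemma \ref{quant}, each interval $[t-2t^{0.9},t]$ contains a time with $D^{-2}\ge ct$. A continuity argument gives $D\le Ct^{-1/2}$ for all large $t$, so all the estimates above hold for all large $t$. The integral bounds follow from \eqref{D3} and \eqref{j}.
\end{proof}

Let $\ell=s-\sigma\sqrt t$, $\hat u=\bar u(x-\ell,t)$ and $\hat\mu=\bar\mu(x-\ell,t)$. The next lemma identifies the chemical potential at the interface.

\begin{lemma}\label{inner}
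Let $\eps_1=1/240$. There is a function $\iota(t)\ge1/t$ such that
\begin{gather}
\|\mu^\flat-W'(u^\flat)\|^2\le\iota,\qquad \Big|\mu^\flat-\hat\mu-\frac\beta{\sqrt t}\Big|\le C\iota\,(1+|y|),\label{i1}\\
\|\iota\|_{L^3(T,2T)}\le CT^{-\frac16-\eps_1}.\label{i2}
\end{gather}
\end{lemma}

\begin{proof}
Put $e=\mu^\flat-W'(u^\flat)$ and $j_*=\|(\mu^\flat-\hat\mu)_x\|_\infty$, and define
\[
\iota=j_*+\|e\|^2+t^{-1/4}j+t^{-1}.
\]

\noindent{\bf Step 1.} By \eqref{r3} and \eqref{mu}, $|\bar\mu(s)|\le Ct^{-1/80}$. Hence $|\ell|\le Ct^{1/2-1/80}$ and $\|\mu^\flat-\hat\mu\|_\infty\le Ct^{-1/80}$. By \eqref{flat} and \eqref{j}, the $L^2$ norm of $(\mu^\flat-\hat\mu)_{xx}$ on each half-line is at most $C(\|w\|+t^{-3/4})$. The inequality $\|\phi_x\|_\infty^3\le C\|\phi\|_\infty\|\phi_{xx}\|^2$ on half-lines therefore gives
\[
j_*^3\le Ct^{-1/80}(\|w\|^2+t^{-3/2}).
\]
Next, $e=s'\Psi-f_{xx}+O(|f\Theta|)$. By Lemma \ref{diss},
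\[
\|e\|^2\le C\min\{t^{-1/2},\ \|w\|^2+j^2+t^{-1}\},
\]
so $\int_T^{2T}\|e\|^6dt\le C/T$. Now \eqref{i2} follows from \eqref{d1}.

\noindent{\bf Step 2.} Since $(-\partial_x^2+W''(v))v'=0$, \eqref{d2} gives $\int\mu v'=O(j_0^2)=O(\iota)$. Comparing the jumps of $\mu^\flat_x$ and $\hat\mu_x$, we get $s'=\sigma/(2\sqrt t)+O(j_*)$. Therefore, for $\pm y>0$,
\[
\mu=\mu^\flat(s)+\frac{\alpha_\pm y}{\sqrt t}-\frac\sigma{2\sqrt t}\Psi+O\big(\iota(1+y^2)\big).
\]
Integration by parts shows that
\[
\int_{\pm y>0}yv'=\pm\Psi(0),\qquad \int\Psi v'=\int(1-v^2)-2\Psi(0).
\]
We multiply the expansion of $\mu$ by $v'$ and integrate. As $\alpha_+-\alpha_-=-\sigma$, the terms containing $\Psi(0)$ cancel, and $\mu^\flat(s)=\beta/\sqrt t+O(\iota)$. Since $\hat\mu(s)=0$, this proves \eqref{i1}.
\end{proof}

\noindent{\bf Proof of Proposition \ref{decay}.} Let $u_0-\bar u_0\in L^p$ and $\theta=\frac12-\frac1{2p}$. If $p=1$, let $x_*$ be given by \eqref{shift}. If $p>1$, put $x_*=0$.

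\noindent{\bf Step 1.} We first correct the wave so that its potential at the front is $\beta/\sqrt t$ to leading order. Continue the two branches $\varphi_\pm$ of $\varphi$ slightly beyond $\sigma$ as solutions of $W'(\varphi)''=-\frac\xi2\varphi'$, and put $\Pi_\pm=\xi\varphi_\pm+2W'(\varphi_\pm)'$. Define
\[
P_\pm=\sqrt t\,\Pi_\pm\Big(\frac{x-x_*+\beta/\alpha_\pm}{\sqrt t}\Big)\mp\frac\beta{\alpha_\pm}.
\]
Both functions solve $P_t=W'(P_x)_x$. At $x=\sigma\sqrt t+x_*$ they differ by $O(t^{-1/2})$, and nearby their slopes are $\pm1+o(1)$. Hence they agree on a smooth curve
\[
\tilde s(t)=\sigma\sqrt t+x_*+O(t^{-1/2}).
\]
Let $\tilde P=P_\pm$ for $\pm(x-\tilde s)\ge0$, and put $\tilde u=\tilde P_x$ and $\tilde\mu=W'(\tilde u)$. Then $\tilde P_t=\tilde\mu_x$, where $\tilde\mu_x$ denotes the pointwise derivative. On each side of $\tilde s$ the function $\tilde\mu$ is increasing, and
\begin{equation}\label{tilde}
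\tilde u\sgn(x-\tilde s)\ge1-\delta,\qquad \tilde\mu(\tilde s\pm)=\frac\beta{\sqrt t}+O(t^{-1}).
\end{equation}
Since $\Pi_\pm(\xi)-u_\pm\xi\to0$ as $\xi\to\pm\infty$,
\[
\int(\tilde u-\bar u_0)=-(u_+-u_-)x_*+\beta\Big(\frac{u_+-1}{\alpha_+}-\frac{u_-+1}{\alpha_-}\Big).
\]
Fix a large $T_0$ and let $r_0=u_0-\tilde u(\cdot,T_0)\in L^p\cap L^\infty$. If $p=1$, then $\int r_0=0$ by \eqref{shift}.

\noindent{\bf Step 2.} Let $T\ge2T_0$. The constants below do not depend on $T$. Let $r(x)$ be the average of $r_0$ over $[x-\sqrt T,x+\sqrt T]$. Then $\|r\|+\|r\|_\infty\le C$ and $r_0=r+Z_{0x}$, where $Z_0$ is the convolution of $r_0$ with a kernel bounded by $\mathbf 1_{[-\sqrt T,\sqrt T]}$. We claim that
\begin{equation}\label{AT}
A_T:=T^{-1/4}\|Z_0\|+T^{1/4}\|r\|+T^{-\eps_1/2}=o(T^\theta).
\end{equation}
Indeed, by Young's inequality the first two terms are at most $CT^\theta\|r_0\|_{L^p}$. They tend to zero if $r_0$ is the derivative of a test function. Such derivatives are dense in $L^p$ for $p>1$, and in the functions of integral zero for $p=1$.

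For $T_0\le t\le T$ we define the anti-derivative
\[
Z=Z_0+\int_0^{T_0}\mu_x\,dt'-\Psi(\cdot-s(T_0))+\int_{T_0}^t(\mu^\flat_x-\tilde\mu_x)\,dt' .
\]
It is continuous with values in $H^1$, and
\[
Z_x=\Delta-r,\qquad \Delta:=u^\flat-\tilde u,\qquad \|Z(T_0)\|\le\|Z_0\|+C .
\]
Let $J$ be the interval between $s$ and $\tilde s$, and let $S=\|Z\|_\infty$. On $J$ the function $\Delta$ has one sign and $|\Delta|\ge1$. Hence $|J|\le2S+|J|^{1/2}\|r\|$, that is,
\begin{equation}\label{J}
|s-\tilde s|\le4S+\|r\|^2 .
\end{equation}

\noindent{\bf Step 3.} Outside $J$, the bounded functions $u^\flat$ and $\tilde u$ take values in the same interval on which $W''\ge k^2$. With $e=\mu^\flat-W'(u^\flat)$, this gives
\[
(\mu^\flat-\tilde\mu)Z_x\ge\frac{k^2}2\Delta^2-C(e^2+r^2)\qquad\text{on }\R\setminus J .
\]
On $J$, by \eqref{i1} and \eqref{tilde}, $\mu^\flat-\tilde\mu$ is the sum of a term $O(\iota(1+|J|))$ and a bounded term having the sign of $\Delta$. For instance, if $\tilde s<s$, the latter term is $\hat\mu-(\tilde\mu-\tilde\mu(\tilde s+))\le0$. Since $1-|r|\ge-r^2$, we get
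\[
(\mu^\flat-\tilde\mu)Z_x\ge-C\iota(1+|J|)-Cr^2\qquad\text{on }J .
\]
For $\kappa\ge0$ and either choice of sign, put
\[
Z_\kappa=(\pm Z-\kappa)_+,\qquad B_\kappa=\int_{\{Z_\kappa>0\}\setminus J}\Delta^2+\|r\|^2\mathbf 1_{\{Z_\kappa\not\equiv0\}} .
\]
We multiply $Z_t=\mu^\flat_x-\tilde\mu_x$ by $\pm Z_\kappa$ and integrate by parts. The jump of $\tilde\mu$ contributes $O(S/t)$. Using the two pointwise bounds and \eqref{J}, we obtain
\begin{equation}\label{level}
\frac d{dt}\|Z_\kappa\|^2+cB_\kappa\le C\big(\iota(1+S^2)+\|r\|^2\big)\mathbf 1_{\{Z_\kappa\not\equiv0\}} .
\end{equation}
We also have
\begin{equation}\label{sob}
\|Z_\kappa\|_\infty^4\le C\|Z_\kappa\|^2B_\kappa .
\end{equation}
To see this, integrate $(Z_\kappa^2)_x$ from $-\infty$ or from $+\infty$, choosing the direction in which the contribution of $\Delta$ on $J$ is nonpositive. In the same way, \eqref{level} without the indicator and \eqref{sob} hold for $Z$ and $B=\int_{\R\setminus J}\Delta^2+\|r\|^2$ in place of $Z_\kappa$ and $B_\kappa$.

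\noindent{\bf Step 4.} The two inequalities for $Z$ and Young's inequality give
\[
\frac d{dt}\|Z\|^2+cB\le C\iota^2\|Z\|^2+C\iota+C\|r\|^2 .
\]
By \eqref{i2}, $\int_{T_0}^\infty\iota^2dt<\infty$ and $\int_{T_0}^T\iota\,dt\le CT^{1/2-\eps_1}$. Gronwall's inequality yields
\[
\sup_{[T_0,T]}\|Z\|^2+\int_{T_0}^TB\,dt\le C\sqrt T\,A_T^2 .
\]
By \eqref{sob} there is therefore a time $t_1\in[T/2,T]$ with $S(t_1)\le CA_T$.

Let $M=\sup_{[t_1,T]}S$ and $Q^2=A_T^2+T^{-\eps_1}M^2$. For $\kappa\ge S(t_1)$, let $m(\kappa)$ be the measure of the set of times in $[t_1,T]$ at which $Z_\kappa\not\equiv0$. Integrating \eqref{level} from $t_1$ and using \eqref{i2} and H\"older's inequality, we find
\[
\sup_{[t_1,T]}\|Z_\kappa\|^2+\int_{t_1}^TB_\kappa\,dt\le CQ^2T^{-1/6}m(\kappa)^{2/3}.
\]
Together with \eqref{sob} this gives
\[
(\kappa'-\kappa)^4m(\kappa')\le CQ^4T^{-1/3}m(\kappa)^{4/3},\qquad \kappa'>\kappa\ge S(t_1).
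\]
We now apply Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KiS}: if a nonincreasing function $m\ge0$ satisfies $(\kappa'-\kappa)^am(\kappa')\le C_*m(\kappa)^b$ for $\kappa'>\kappa\ge\kappa_0$, with $a>0$ and $b>1$, then $m(\kappa_0+d)=0$ for $d^a=2^{ab/(b-1)}C_*m(\kappa_0)^{b-1}$. Since $m\le T$ and $Z$ is continuous, we obtain $M\le S(t_1)+CQ$. For large $T$ it follows that $M\le CA_T$. By \eqref{J} and \eqref{AT},
\[
|\ell(T)-x_*|\le CA_T+CT^{-1/2}=o(T^\theta).
\]
This proves the assertions on $\ell$.

\noindent{\bf Step 5.} At time $T$, let $\phi=u-\mathcal U(\cdot-\ell,T)=u^\flat-\hat u$. This function is continuous, and $\|\phi_x\|\le CT^{-1/4}$ by \eqref{d1}. For any interval $I$ of length $L\le\sqrt T$,
\[
\Big|\int_I\phi\Big|\le2M+L^{1/2}\|r\|+\|\tilde u-\hat u\|_{L^1}\le CT^\theta ,
\]
because $\|\tilde u-\hat u\|_{L^1}\le C(1+|\ell|)$. Hence $\|\phi\|_\infty\le CT^\theta L^{-1}+CL^{1/2}T^{-1/4}$. The choice $L=T^{1/6+2\theta/3}$ gives \eqref{rate}. \qed

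\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Global existence and assertion (i) follow from Lemma \ref{basic} and Proposition \ref{single}. Assertions (ii) and (iii) are the content of Proposition \ref{decay}. \qed

\end{document}
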